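\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\T{{\R/\Z}}
\def\cyl{\T\times\R}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\ba{{\mathbf a}}
\def\ml{{\mathbf m}_\ell}
\def\one{{\mathbf 1}}
\def\Alt{A_{\la,\tau}}
\def\Omegalt{\Omega_{\la,\tau}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the interior of solenoidal attractors of the cylinder}
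\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omegalt$ be the attractor of the map
$$
(\theta,t)\mapsto(\ell\theta,\la t+\tau(\theta))
$$
of $\cyl$, where $\ell\ge2$ is an integer, $0<\la<1$ and $\tau$ is Lipschitz. We prove that $\Omegalt$ has non-empty interior if and only if $\la\ell>1$ and $\Omegalt$ is not a Jordan curve. No genericity or transversality is assumed. Thus, for every non-constant $\tau$, the attractor has interior for all $\la\in(1/\ell,1)$ with finitely many exceptions.

We obtain the interior from a covering property: some finite union of squares, carrying as much of the physical measure as we wish, is contained in an iterate of its own interior. Consequently the interior survives all $\mathcal C^0$ small perturbations of the map.
\end{abstract}

\maketitle

\section{Introduction.}

Fix an integer $\ell\ge2$. A number $\la\in(0,1)$ and a continuous function $\tau:\T\to\R$ determine the endomorphism
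$$
\begin{array}{rccc}
\Alt:&\cyl&\to&\cyl\\
&(\theta,t)&\mapsto&(\ell\theta,\la t+\tau(\theta)).
\end{array}
$$
All orbits approach the attractor $\Omegalt$, the compact set of points admitting a bounded backward orbit. This set is the support of the physical measure $\mu$ of $\Alt$, see~\cite{Ts}.

Two things visibly prevent $\Omegalt$ from having interior points. If the Jacobian $\la\ell$ is less than $1$, then $\Omegalt$ has zero area. If $\tau(\theta)=g(\ell\theta)-\la g(\theta)$ for a continuous $g:\T\to\R$, then $\Omegalt$ is the graph of $g$. Bam\'on, Kiwi, Rivera-Letelier and Urz\'ua~\cite{BKRU} proved that the latter happens exactly when $\Omegalt$ is a Jordan curve. For a non-constant Lipschitz $\tau$ they showed that it happens for only finitely many $\la$, and that $\Omegalt$ is an annulus when $\la$ is close to $1$. They also announced that, for any $\la>1/\ell$, most $\mathcal C^2$ functions give an attractor with interior.

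We decide the question for every Lipschitz function and every $\la$.

\begin{theorem}\label{main-th}
Let $\tau:\T\to\R$ be Lipschitz and $\la\in(0,1)$. Then $\Omegalt$ has non-empty interior if and only if $\la>1/\ell$ and $\Omegalt$ is not a Jordan curve. In that case $\Omegalt$ is the closure of its interior.
\end{theorem}

So each non-constant Lipschitz $\tau$ gives an attractor with interior for all but finitely many $\la\in(1/\ell,1)$. The exceptions can be detected from the Fourier coefficients of $\tau$ \cite[Section 3.2]{BKRU}. For $\tau(\theta)=\cos2\pi\theta$ there are none.

\subsection{On the persistence of the interior.}
Let $U_0=\T\times(-T_0,T_0)$ satisfy $\Alt(\overline{U_0})\subset U_0$. The attractor of a continuous map $F:\overline{U_0}\to U_0$ is $\Omega_F=\bigcap_{n\ge0}F^n(\overline{U_0})$. The main implication of Theorem~\ref{main-th} is a consequence of the following statement.

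\begin{theorem}\label{cover-th}
Assume that $\tau$ is Lipschitz, that $\la>1/\ell$ and that $\Omegalt$ is not a Jordan curve. For each $\eps>0$ there is a finite union of closed squares $W$ with $\mu(W)>1-\eps$ such that:

{\rm(1)} $W\subset\Alt^N(\interior W)$ for some $N\ge1$.

{\rm(2)} $W\subset\Omega_F$ for every continuous $F:\overline{U_0}\to U_0$ that is uniformly close enough to $\Alt$.
\end{theorem}

For fixed $\la$, the functions giving Jordan curves form a proper linear subspace. Hence, if $\la>1/\ell$, the attractor has interior for an open and dense set of $\tau$ in $\mathcal C^r$, for each $r=0,1,\dots,\infty$. This includes the statement announced in~\cite{BKRU}.

\subsection{On the proof.}
The usual way of finding interior points is to show that $\mu$ has a continuous density. This cannot work here, since even for smooth $\tau$ the density need not be square integrable (Subsection~\ref{bad-ss}). We do obtain absolute continuity along the way, but that is not enough: even a self-similar set can have positive area and no interior~\cite{CJPPS}.

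The difficulty is that a hole in the attractor is decided by the backward orbits of a single point, while a Lipschitz function is under control only almost everywhere. We choose an \emph{arbitrary} point in each square of side $\ell^{-n}$ and follow it backward along the branches of a $\mu$-typical point of the same square. We show that, after a time proportional to $n$, these orbits are spread out at a finer scale $\ell^{-(1+\kappa)n}$. It follows that if a union of fine squares carries almost all of $\mu$, then one of its iterates contains \emph{whole} squares of a coarser grid that carry almost all of $\mu$. Combined with a mixing estimate, this yields a self-map of a finite collection of unions of squares. A periodic point of that map is the set $W$.

\subsection{How large is the boundary?}
By Theorem~\ref{cover-th} the boundary of a fat attractor has $\mu$-measure zero. Our argument gives no rate, and leaves the following open.

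\medskip\noindent{\bf Problem.} {\it For Lipschitz $\tau$, does the boundary of $\Omegalt$ have zero area? Does the interior have finitely many components?}

\subsection{Notes and references.}
Tsujii~\cite{Ts} proved that $\mu$ is absolutely continuous for $\la\ell>1$ and generic $\tau$ of class $\mathcal C^2$. Avila, Gou\"ezel and Tsujii~\cite{AGT} obtained Sobolev regularity of the density, and with it non-empty interior when $\la^3\ell>1$, for an open and dense set of $\tau$ in $\mathcal C^r$, $r\ge4$. They also report an announcement by Bam\'on, Kiwi and Rivera-Letelier on generic non-linear hyperbolic maps of the annulus. We know of no published proof of either announcement. Among non-linear maps, our results only concern those close to some $\Alt$. For typical forcing functions in higher dimensions see~\cite{GPU}.

Without genericity, Ren~\cite{Re} computed the dimension of $\mu$ for analytic $\tau$, following the work of Ren and Shen~\cite{RS} on Weierstrass-type functions; see also~\cite{LPTX}. Leclerc and Ren~\cite{LR} proved Fourier decay for analytic skew products.

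Several ideas are borrowed. Section~\ref{overlap-s} follows the entropy growth strategy of Hochman~\cite{Ho} and B\'ar\'any, Hochman and Rapaport~\cite{BHR}, with smoothed entropies as in Varj\'u~\cite{Va}; no inverse theorem is needed. Section~\ref{transfer-s} builds on the orthogonality of transversal branches used in~\cite{Ts,AGT}, and is close in spirit to Dolgopyat's estimates~\cite{Do}. The plan of first raising the dimension of a random walk and then applying an $L^2$ estimate comes from homogeneous dynamics~\cite{BFLM,BH}, and submodularity is used for that purpose in~\cite{BH}. Covering properties such as (1) are familiar from blenders~\cite{BD} and recurrent compact sets~\cite{MY}.

\subsection{Outline.}
Section~\ref{prelim-s} describes the unstable curves and settles the case $\la\ell\le1$. In Section~\ref{overlap-s} we count the unstable curves that pass close to a typical point, and show that exponentially few of them share a direction. Section~\ref{transfer-s} turns this count into an $L^2$ estimate for the transfer operator, from which absolute continuity and a uniform mixing property follow. Section~\ref{backward-s} contains the spreading of backward orbits and the proofs of both theorems. Section~\ref{example-s} gives two examples.

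\section{Preliminaries}\label{prelim-s}

From now on $\tau$ is Lipschitz, and we write $A$ and $\Omega$ for $\Alt$ and $\Omegalt$. Logarithms and entropies are taken in base $\ell$. Put
$$
\alpha=\log(1/\la),\qquad \gamma=\la/\ell ,
$$
so that $\la\ell>1$ means $\alpha<1$. We write $|E|$ for Lebesgue measure and $\ml$ for multiplication by $\ell$ on $\T$, and we set $\cR\phi(\theta)=\ell^{-1}\sum_{y\in\ml^{-1}(\theta)}\phi(y)$. For integrable $\phi$ we have $\cR^k\phi\to\int\phi$ in $L^1$. The letter $C$ denotes constants that depend only on $\ell,\la,\tau$, unless a subscript says otherwise.

\subsection{The solenoid and the unstable curves.}
Let $\Sigma=\{0,\dots,\ell-1\}^\N$, with shift $\sigma$. For $\theta\in\R$ and $a\in\Sigma$ put $\theta_0=\theta$ and $\theta_k=(\theta_{k-1}+a_k)/\ell$. Fix a bounded Borel version $\tau'$ of the derivative and let
$$
S(\theta,a)=\sum_{k\ge1}\la^{k-1}\tau(\theta_k),\qquad
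Y(\theta,a)=\sum_{k\ge1}\la^{k-1}\ell^{-k}\tau'(\theta_k).
$$
For almost every $\theta$, all the functions $S(\cdot,a)$ are differentiable at $\theta$ with derivative $Y(\theta,a)$. Also $S(\theta+1,a)=S(\theta,a+1)$, where $a+1$ is the $\ell$-adic sum.

We identify the solenoid with $\cS=[0,1)\times\Sigma$, and let $\PP$ be the product of Lebesgue measure and the uniform Bernoulli measure. The map $T(\theta,a)=(\theta_1,\sigma a)$ preserves $\PP$ and is mixing. Each $\theta_k$ is uniformly distributed, and determines $\theta,a_1,\dots,a_k$. The random points
$$
p_k=(\theta_k,S\circ T^k)
$$
satisfy $A(p_{k+1})=p_k$ and have law $\mu$. The image of $p_0$ is $\Omega$ \cite[Proposition~2.5]{BKRU}.

Let $S_k(y)=\sum_{i<k}\la^{k-1-i}\tau(\ell^iy)$ and $Y_k=\ell^{-k}S_k'$. Then $A^k(y,t)=(\ell^ky,\la^kt+S_k(y))$ and
\begin{equation}\label{self-e}
S=S_k(\theta_k)+\la^kS\circ T^k,\qquad Y=Y_k(\theta_k)+\gamma^kY\circ T^k .
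\end{equation}
Fix $R\ge1$ bounding $|S|$, $|Y|$ and all $|S_k|$, $|Y_k|$.

The function $g=S(\cdot,0)$ satisfies $g(\ell\theta)=\la g(\theta)+\tau(\theta)$ on $\R$. By \cite[Proposition 3.1]{BKRU},
\begin{equation}\label{jordan-e}
\text{if $S(\cdot,0)$ is $1$-periodic, then $\Omega$ is a graph, hence a Jordan curve.}
\end{equation}

\subsection{Attractors with empty interior.}
That $\Omega$ is not an annulus when $\la\ell=1$ is \cite[Proposition 4.4]{BKRU}. A little more is true.

\begin{proposition}\label{thin-p}
If $\la\ell\le1$, then $\Omega$ has empty interior.
\end{proposition}

\begin{proof}
Since $A(\Omega)=\Omega$, we have $\la\ell|\Omega|=\int_\Omega\#(A^{-1}(z)\cap\Omega)\,dz\ge|\Omega|$. This settles the case $\la\ell<1$. If $\la\ell=1$, almost every point of $\Omega$ has a single preimage in $\Omega$. As $A$ is open, it maps $\interior\Omega$ injectively into itself.

Suppose that $\interior\Omega$ contains a segment $I\times\{t_0\}$. By injectivity of $A^m$, the function $u_m(y)=S_m(y+\ell^{-m})-S_m(y)$ does not vanish on $I_m=I\cap(I-\ell^{-m})$. So
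$$
\int_{I_m}|u_m|=\Big|\int_{I_m}u_m\Big|\le2R\ell^{-m}.
$$
On the other hand $u_m(\theta_m)$ converges uniformly to $u=S(\theta+1,a)-S(\theta,a)$, so by mixing the left-hand side tends to $|I|\,\EE|u|$. Thus $u\equiv0$, and $\Omega$ is a graph by \eqref{jordan-e}. This is a contradiction.
\end{proof}

\subsection{Separation of unstable curves.}
\emph{From here until the proofs of the theorems we assume that $\alpha<1$ and that $\Omega$ is not a Jordan curve.}

\begin{lemma}\label{atom-l}
For almost every $\theta$, the law of $Y(\theta,\cdot)$ has no atoms.
\end{lemma}

\begin{proof}
Let $\phi(\theta)$ be the largest mass of a point. By \eqref{self-e}, the law at $\theta$ is the average of $\ell^k$ affine images of the laws at the points of $\ml^{-k}(\theta)$. So $\phi\le\cR\phi$. Both sides have the same integral, hence $\phi$ is almost everywhere equal to a constant $\phi_0$.

Suppose $\phi_0>0$. An atom of mass $\phi_0$ must be an atom of each of the $\ell^k$ images, and these are supported in intervals of length $2R\gamma^k$. So $Y(\theta,a)$ is independent of $a$ for almost every $\theta$. Then $S(\theta+1,0)-S(\theta,0)$ is constant on $\R$, and the constant is zero because $S$ is bounded. This contradicts \eqref{jordan-e}.
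\end{proof}

\begin{lemma}\label{separation-l}
There is an integer $B$ such that, with probability tending to $1$ as $n\to\infty$, we have $|S(\theta,a')-S(\theta,a)|>\la^{Bn}$ for every $a'\ne a$ with $\sigma^na'=\sigma^na$.
\end{lemma}

\begin{proof}
By Lemma~\ref{atom-l} there are $s$ and a set $X_1$ with $|X_1|>9/10$ such that, for $\theta\in X_1$, no interval of length $(4R+4)\gamma^s$ contains $Y_s(y)$ for more than $\ell^s/16$ points $y\in\ml^{-s}(\theta)$. Put $\phi(y,e)=(S_s(y+e)-S_s(y))/(\ell^se)$. By Egorov's theorem there are $l_0$ and $X_2$ with $|X_2|>9/10$ such that $|\phi(y,e)-Y_s(y)|\le\gamma^s$ for $y\in X_2$ and $0<|e|\le\ell^{-l_0s}$.

Call $l\ge l_0$ \emph{good} if $\theta_{n+ls}\in X_1$ and $\theta_{n+(l+1)s}\in X_2$. Let $M=\ell n$. By the ergodic theorem, with probability tending to $1$ at least $M/2$ of the indices $l<M$ are good.

Fix $\theta$ and the first $n$ digits of $a$ and of $a'$. Let $e=\theta_n'-\theta_n$, so that $\ell^{-n}\le|e|<1$. Up to an additive constant,
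$$
S(\theta,a')-S(\theta,a)=\la^ne\sum_{l\ge0}\gamma^{ls}\,\phi\big(\theta_{n+(l+1)s},\,e\ell^{-(l+1)s}\big).
$$
If $|S(\theta,a')-S(\theta,a)|\le\la^n\ell^{-n}\gamma^{Ms}$, the series lies in a prescribed interval of length $2\gamma^{Ms}$. Then for every good $l<M$ the number $Y_s(\theta_{n+(l+1)s})$ lies in an interval of length $(4R+4)\gamma^s$ determined by $\theta_{n+ls}$. Sum over the possible sets of good indices. The probability that this occurs with at least $M/2$ good indices is at most $2^M16^{-M/2}=2^{-M}$. There are fewer than $\ell^n$ choices of $a'$, and $\ell^n2^{-M}\to0$.
\end{proof}

\section{Overlaps of unstable curves}\label{overlap-s}

On average, about $(\la\ell)^q=\ell^{(1-\alpha)q}$ branches of $A^q$ pass within $\la^q$ of a given point. We show that, after discarding a small proportion of the branches, this number is essentially never exceeded, and that exponentially fewer branches have a given slope.

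\begin{proposition}\label{count-p}
There is $c_1\in(0,1)$ with the following property. Given $\eps,\eta>0$, there are arbitrarily large $q$ and compact sets $\Gamma\subset\T$ with $|\Gamma|>1-\eta$ such that, for every $\theta$:

{\rm(1)} A closed interval of length $\la^q$ contains $S_q(y)$ for at most $\ell^{(1-\alpha+\eps)q}$ points $y\in\Gamma\cap\ml^{-q}(\theta)$.

{\rm(2)} A closed rectangle with sides $\la^q$ and $\gamma^q$ contains $(S_q(y),Y_q(y))$ for at most $\ell^{(1-\alpha-c_1)q}$ points $y\in\Gamma\cap\ml^{-q}(\theta)$.

{\rm(3)} The difference quotients of $S_q$ converge to $\ell^qY_q$ uniformly on $\Gamma$. In particular $Y_q|_\Gamma$ is continuous.
\end{proposition}

We treat two cases together. Either $d=1$, $J=S$, $J_k=S_k$ and $D=\la$; or $d=2$, $J=(S,Y)$, $J_k=(S_k,Y_k)$ and $D=\operatorname{diag}(\la,\gamma)$. In both cases $J=J_k(\theta_k)+D^kJ\circ T^k$. Let $\cD_k$ be the image under $D^k$ of the partition of $\R^d$ into unit cubes. For the standard facts on entropy $H$ and mutual information $I$ used below, see~\cite{CT}.

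\subsection{Gaussian smoothing.}
For real $k\ge0$ let $O_k=J+D^k\zeta$, where $\zeta=\zeta^{(k)}$ is a standard Gaussian vector. The noises are independent of $(\theta,a)$, and are coupled so that, for $k'<k$, we get $O_{k'}$ by adding an independent Gaussian vector to $O_k$. Put
$$
\cI(k)=I(J;O_k\mid\theta)=H(\cD_k(J)\mid\theta)+O(1),
$$
$$
\Delta_s(k)=\cI(k)-\cI(k-s)=I(J;O_k\mid O_{k-s},\theta).
$$
Conditioning decreases the differential entropy of $O_k$. So, for every function $\cG$ of $(\theta,a)$ that determines $\theta$,
\begin{equation}\label{cond-e}
I(J;O_k\mid O_{k-s},\cG)\le\Delta_s(k).
\end{equation}
For $\cG=\theta_m$ the left-hand side equals $\Delta_s(k-m)$. Hence $\Delta_s$ is non-decreasing along the integers, the limit $h=\lim\cI(k)/k$ exists, and $\Delta_s(k)\uparrow sh$ for each integer $s$. Given $\theta$, the variable $\cD_k(J)$ takes $O(\ell^k)$ values, so $h\le1$. If $d=1$, then also $h\le\alpha$.

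Let $\varphi_{\theta,k}$ be the density of $D^{-k}J(\theta,\cdot)+\zeta$, and let $V_i(\theta,k)=\|\partial_i\varphi_{\theta,k}\|_1\le1$. The density $\varphi_{\theta,k+m}$ is an average of translates of the $\varphi_{y,k}$ with $y\in\ml^{-m}(\theta)$. So $V_i(\cdot,k+m)\le\cR^mV_i(\cdot,k)$. Therefore $\int V_i(\theta,k)\,d\theta$ decreases along the integers to a limit $V_i$. Since $\cR^mV_i(\cdot,k)$ tends to its mean, $V_i(\cdot,k)\to V_i$ in $L^1$.

\begin{lemma}\label{fisher-l}
{\rm(1)} If $V_1=0$, then $h=\alpha$ when $d=1$, and $h>\alpha$ when $d=2$.

{\rm(2)} If $V_1>0$, there is $c_0>0$ such that the measure of the set of $\theta$ satisfying
$$
\|\varphi_{\theta,j}-\varphi_{\theta,j}(\cdot-v)\|_1\ge c_0|v|\quad\text{for all }|v|\le c_0
$$
tends to $1$ as the integer $j$ tends to infinity.
\end{lemma}

\begin{proof}
Let $\Phi_i(k)=\EE\big(\EE[\zeta_i\mid O_k,\theta]^2\big)\le1$. This is the Fisher information of $\varphi_{\theta,k}$ in the $i$-th variable, averaged over $\theta$. Likewise $\int V_i(\theta,k)\,d\theta=\EE\big|\EE[\zeta_i\mid O_k,\theta]\big|$. By de Bruijn's identity,
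\begin{equation}\label{bruijn-e}
\cI'(k)=\alpha(1-\Phi_1(k))+(1+\alpha)(1-\Phi_2(k)),
\end{equation}
where the last term is absent if $d=1$. Conditioning on $\theta_1$ gives $\Phi_i(k+1)\le\Phi_i(k)$. Adding noise decreases Fisher information, so $\Phi_i(k')\le\gamma^{-2}\Phi_i(k)$ for $k-1\le k'\le k$. As $\zeta$ has finite fourth moment, $V_i=0$ therefore implies $\Phi_i(k)\to0$ along the reals.

(1) For $d=1$ this is now immediate. For $d=2$ we have $\Phi_2(k)<1$ for every $k$: equality would make $Y$ a function of $(O_k,\theta)$, hence of $\theta$, against Lemma~\ref{atom-l}. So $h\ge\alpha+(1+\alpha)\int_0^1(1-\Phi_2)>\alpha$.

(2) The second derivatives of $\varphi_{\theta,j}$ are uniformly bounded in $L^1$. So it suffices to bound $\|v\cdot\nabla\varphi_{\theta,j}\|_1/|v|$ from below, which is immediate if $d=1$. Let $d=2$. Then $V_2>0$, since otherwise \eqref{bruijn-e} gives $h>1$. We get $\varphi_{\theta,j-m}$ from $\varphi_{\theta,j}$ by applying $D^m$ and adding noise. Hence $\|v\cdot\nabla\varphi_{\theta,j}\|_1\ge\|D^mv\cdot\nabla\varphi_{\theta,j-m}\|_1$, and
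$$
\|v\cdot\nabla\varphi_{\theta,j}\|_1\ge\max\Big\{V_2(\theta,j)|v_2|-|v_1|,\ \la^m\big(V_1(\theta,j-m)|v_1|-\ell^{-m}|v_2|\big)\Big\}.
$$
Fix $m$ with $\ell^{-m}\le V_1V_2/16$. On a set of measure tending to $1$ we have $V_2(\theta,j)\ge V_2/2$ and $V_1(\theta,j-m)\ge V_1/2$. Use the first bound if $|v_1|\le V_2|v_2|/4$, and the second otherwise.
\end{proof}

\subsection{Growth of entropy.}

\begin{lemma}\label{growth-l}
If $V_1>0$, then $h=1$.
\end{lemma}

\begin{proof}
Suppose $h<1$. We choose integers $s,u,s',j$ in this order, and then let $n\to\infty$. Write $\ba=(a_1,\dots,a_n)$.

\emph{Step 1: small translations.} The entropy $H(\cD_k(J)\mid\theta,\sigma^na)$ is at most $hn+o(n)$ for $k=n$. By Lemma~\ref{separation-l} and Fano's inequality it is at least $n-o(n)$ for $k=Bn$. Its increments in $k$ are bounded. So, with $\delta=(1-h)/(2B)$, there are integers $k=k(n)$ such that $k-n\to\infty$ and
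\begin{equation}\label{scale-e}
H(\cD_{k+s}(J)\mid\cD_k(J),\theta,\sigma^na)\ge\delta s.
\end{equation}
Put
$$
k'=k-u,\quad m=k'-j,\quad U=J_m(\theta_m),\quad \cG=(\theta,a_{n+1},\dots,a_m,\cD_k(U)).
$$
Let $\ba'$ be a copy of $\ba$ which, given $\cG$, is independent of everything else. Define $\theta_m'$ and $U'$ by replacing $\ba$ with $\ba'$. The points $\theta_m,\theta_m'$ are uniformly distributed and within $\ell^{n-m}$ of each other. Lusin's theorem, applied to $y\mapsto J(y,\cdot)\in L^1(\Sigma)$, gives
\begin{equation}\label{lusin-e}
\EE\,|J(\theta_m,\sigma^ma)-J(\theta_m',\sigma^ma)|\to0 .
\end{equation}

The same holds if $\ba'$ is an independent uniform word. So the bounded variable $D^{-m}(J-U)$ is, up to $o(1)$ in $L^1$, a function of $(\theta,\sigma^na)$. Let $i\in\{k,k+s\}$, and note that $i-m$ is fixed. Given $(\theta,\sigma^na)$ and either one of $\cD_i(J),\cD_i(U)$, the other has entropy at most $C+o(1)$. By \eqref{scale-e} we get $H(\cD_{k+s}(U)\mid\cG)\ge\delta s-C$.

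Given $\cG$, the variable $\cD_{k+s}(U)$ takes at most $C\ell^{3s}$ values. Comparing $U$ with $U'$, we find
$$
\delta s-C\le C+(3s+C)\,\PP\big(U-U'\notin D^{k+s}[-1,1]^d\big).
$$
Fix $s$ so large that this probability must be at least $\delta/4$. Then $v=D^{-k'}(U-U')$ always satisfies $|v|\le2\la^u$, and satisfies $|v|\ge\gamma^{s+u}$ with probability at least $\delta/4$. Fix $u$ with $2\la^u\le c_0$.

\emph{Step 2: they are visible at scale $k'$.} The pair $(\cG,\ba)$ carries the same information as $\theta_m$. Given it, $D^{-k'}O_{k'}$ has density $\varphi_{\theta_m,j}(\cdot-D^{-k'}U)$. By \eqref{lusin-e}, $\EE\|\varphi_{\theta_m,j}-\varphi_{\theta_m',j}\|_1\to0$. Suppose that $j$ is large. By Lemma~\ref{fisher-l}(2), the densities corresponding to $\ba$ and $\ba'$ are at $L^1$ distance at least $c_0\gamma^{s+u}/2$ with probability at least $\delta/8$. Pinsker's inequality gives
$$
I(\ba;O_{k'}\mid\cG)\ge\delta'
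$$
for large $n$, where $\delta'>0$ does not depend on $j$.

\emph{Step 3: they are invisible at a coarser scale.} Since $\sigma^ma$ is independent of $(\ba,\cG)$, we have $I(\ba;O_{k'-s'}\mid\cG)\le I(\ba;O_{k'-s'}\mid\cG,\sigma^ma)$. The latter is at most the mean relative entropy between the two Gaussian laws corresponding to $\ba$ and $\ba'$. By \eqref{lusin-e} this is at most $C\,\EE|D^{s'}v|^2+o(1)\le C\la^{2s'}+o(1)$. Fix $s'$ so that it is eventually less than $\delta'/2$.

\emph{Step 4.} By the chain rule and \eqref{cond-e},
\begin{align*}
\delta'/2&\le I(\ba;O_{k'}\mid O_{k'-s'},\cG)\\
&=I(J;O_{k'}\mid O_{k'-s'},\cG)-I(J;O_{k'}\mid O_{k'-s'},\theta_m)
\le s'h-\Delta_{s'}(j).
\end{align*}
This is false for large $j$.
\end{proof}

\subsection{Proof of Proposition~\ref{count-p}.}
If $d=1$, then $h\le\alpha<1$, so the two lemmas give $V_1=0$ and $h=\alpha$. If $d=2$, they give $h>\alpha$ whether or not $V_1$ vanishes; in this case let $c_1=(h-\alpha)/2$.

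Fix $\delta>0$ and a large $s$. Let $\nu(y)$ be the number of $y'$ with $\ml^s(y')=\ml^s(y)$ and $\cD_s(J_s(y'))=\cD_s(J_s(y))$. Then
$$
\int\log\nu=s-H(\cD_s(J_s(\theta_s))\mid\theta)\le(1-h+\delta)s .
$$
For $q=Ms$, let $\Gamma_q$ be the set of values of $\theta_q$ for which $\sum_{l=1}^M\log\nu(\theta_{ls})\le(1-h+2\delta)q$. By the ergodic theorem $|\Gamma_q|\to1$.

Fix $\theta$ and a translate $Q$ of $D^q[0,1]^d$. We have $J_q(\theta_q)=\sum_{l<M}D^{ls}J_s(\theta_{(l+1)s})$. If this lies in $Q$, then for each $l$ the point $J_s(\theta_{(l+1)s})$ lies in one of $C$ cells of $\cD_s$ determined by $\theta_{ls}$. Summing over one block of digits at a time gives
$$
\sum_{\theta_q:\,J_q(\theta_q)\in Q}\ \prod_{l=1}^M\nu(\theta_{ls})^{-1}\le C^M\le\ell^{\delta q}.
$$
So at most $\ell^{(1-h+3\delta)q}$ of these $\theta_q$ belong to $\Gamma_q$. Take $\delta$ small and intersect the sets obtained for $d=1$ and $d=2$. This gives (1) and (2). By Egorov's theorem, a compact subset of almost the same measure also satisfies (3). \qed

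\section{The transfer operator}\label{transfer-s}

Let
$$
Pf(z)=(\la\ell)^{-1}\sum_{A(z')=z}f(z').
$$
This operator preserves integrals and does not increase the $L^1$ norm. On measures it acts as $A_*$. We have
\begin{equation}\label{deriv-e}
\partial_tP^kf=\la^{-k}P^k\partial_tf,\qquad
\partial_\theta P^kf=\ell^{-k}P^k\partial_\theta f-\la^{-k}P^k(Y_k\,\partial_tf).
\end{equation}
Write $\langle t\rangle=1+|t|$ and $\|g\|=\|\langle t\rangle^4g\|_2$.

We say that $g$ has \emph{frequency} $1/r$ if the Fourier transform of each $g(\theta,\cdot)$ vanishes outside $\{1\le r|\xi|\le2\ell\}$. In this case we put $|g|_r=r\|\partial_\theta g\|$. For $r\le1$, Bernstein's inequality gives $r\|\partial_tg\|\le C\|g\|$. If $w$ depends only on $\theta$, then $P^k(wg)$ has frequency $1/(\la^kr)$.

\subsection{One block.}
Put $c_2=\min\{c_1/32,\alpha\}$ and $\eps=c_2/100$. Given $\eta>0$, take a large $q$ and a set $\Gamma$ from Proposition~\ref{count-p}, with $|\Gamma|>1-\eps\eta$. Constants denoted by $C$ do not depend on these choices. Let
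$$
\chi_r(y)=\min\{1,(2-\dist(y,\Gamma)/r)_+\}.
$$

\begin{lemma}\label{block-l}
There is $r_0>0$, depending on $q$ and $\Gamma$, with the following property. Let $r\le r_0$, let $g$ have frequency $1/r$, and put $r'=\la^qr$. Then $g'=P^q(\chi_rg)$ satisfies
\begin{gather}
\|g'\|\le C\ell^{\eps q}\|g\|,\qquad |g'|_{r'}\le C\ell^{\eps q}(\|g\|+\gamma^q|g|_r),\label{neutral-e}\\
\|g'\|\le C\ell^{-c_2q}(\|g\|+|g|_r).\label{gain-e}
\end{gather}
The function $P^q((1-\chi_r)g)$ satisfies \eqref{neutral-e} with $\ell^{q/2}$ in place of $\ell^{\eps q}$.
\end{lemma}

\begin{proof}
We begin with a remark. Take some of the points $y\in\ml^{-q}(\theta)$, and for each one a point $y^*\in\Gamma$ within $3r$ of it. If $r$ is small, the points $y^*$ obey the bounds (1) and (2) of Proposition~\ref{count-p}. Otherwise we let $r\to0$ and, by compactness and (3), obtain a violation of these bounds over a single point $\theta$.

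For any $u$, the Cauchy--Schwarz inequality gives $\|P^qu\|_2\le\la^{-q/2}\|u\|_2$. If $A^q(y,t')=(\theta,t)$ and $|t|\ge2R$, then $\langle t\rangle\le C\la^q\langle t'\rangle$. Hence
\begin{equation}\label{weight-e}
\|P^qu\|\le C\|P^qu\|_2+C\la^{3q}\|u\| .
\end{equation}

Suppose that $u$ is supported over the $3r$-neighborhood of $\Gamma$. For fixed $\theta$, write $P^qu(\theta,\cdot)=\sum_yu_y$, with one term for each $y\in\ml^{-q}(\theta)$. Put $n_y=(\la\ell)^{-q}\la^{q/2}\|\langle t\rangle^4u(y,\cdot)\|_2$. Then
\begin{equation}\label{decay-e}
\int|u_yu_{y'}|\,dt\le Cn_yn_{y'}\big\langle\la^{-q}(S_q(y)-S_q(y'))\big\rangle^{-4},
\end{equation}
and $\int\sum_yn_y^2\,d\theta=\ell^{-(1-\alpha)q}\|u\|^2$. By the bound (1), Schur's test and \eqref{weight-e},
\begin{equation}\label{schur-e}
\|P^qu\|\le C\ell^{\eps q}\|u\| .
\end{equation}
Together with \eqref{deriv-e}, this proves \eqref{neutral-e}. The last assertion follows in the same way from $\|P^qu\|\le C\la^{-q/2}\|u\|$.

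It remains to prove \eqref{gain-e}. By \eqref{weight-e} it suffices to bound $\|g'\|_2$. Divide the circle into equal intervals $I$, of length between $1/2$ and $1$ times $r\ell^{q-c_1q/4}$. Let $I_b$ denote the components of $\ml^{-q}(I)$. Let $u=\chi_rg$, and let $\bar u$ be obtained by averaging $u(\cdot,t)$ over each $I_b$. By Poincar\'e's inequality and \eqref{schur-e},
$$
\|P^q(u-\bar u)\|_2\le C\ell^{(\eps-c_1/4)q}(\|g\|+|g|_r).
$$

Fix $I$, and consider only those $b$ for which $\chi_r$ does not vanish identically on $I_b$. Choose $y_b\in\Gamma$ within $3r$ of all points of $I_b$, and put $s_b=S_q(y_b)$ and $\upsilon_b=Y_q(y_b)$. By (3), the function $S_q\circ(\ml^q|_{I_b})^{-1}$ differs by $o(r)$ from an affine function $L_b$ of slope $\upsilon_b$. Here $o(\cdot)$ refers to $r\to0$ with $q$ fixed. By Bernstein's inequality we may replace $P^q\bar u$ over each $I$ by $\sum_bg_b$, where
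$$
g_b(\theta,t)=(\la\ell)^{-q}\,\bar u\big(I_b,\la^{-q}(t-L_b(\theta))\big),
$$
at a total cost $o(1)\|g\|$ in $L^2$.

Put $n_b=\ell^{-(1-\alpha)q/2}\|\one_{I_b}\bar u\|$. As in \eqref{decay-e}, the scalar product of $g_b$ and $g_{b'}$ over $I\times\R$ is at most $Cn_bn_{b'}\langle\la^{-q}(s_b-s_{b'})\rangle^{-4}$ in absolute value. We can also compute it by the Fourier transform in $t$. For $|\xi|\ge1/r'$,
$$
\Big|\int_Ie^{-i\xi(L_b-L_{b'})}d\theta\Big|\le\frac{2r'}{|\upsilon_b-\upsilon_{b'}|}.
$$
So if $|\upsilon_b-\upsilon_{b'}|>\gamma^q\ell^{c_1q/2}$, the scalar product is at most $C\ell^{-c_1q/4}n_bn_{b'}$. For these pairs we take the geometric mean of the two estimates and count by (1). The remaining pairs we count by (2). Schur's test gives
$$
\Big\|\sum_bg_b\Big\|_{L^2(I\times\R)}^2\le C\big(\ell^{(\eps-c_1/8)q}+\ell^{-c_1q/2}\big)\sum_b\|\one_{I_b}\bar u\|^2 .
$$
Summing over $I$ yields at most $C\ell^{-c_1q/16}\|g\|^2$, and \eqref{gain-e} follows.
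\end{proof}

\subsection{Many blocks.}
Call a word $e\in\{0,1\}^N$ \emph{admissible} if, for every $l\le N$, at most $\eps l$ of its first $l$ letters are $0$. Write $\chi^1=\chi$ and $\chi^0=1-\chi$. For $k=Nq$ and $m\in\R$ define
$$
w_{k,m}(y)=\sum_{e\text{ admissible}}\ \prod_{l=1}^N\chi^{e_l}_{r_l}(\ell^{k-lq}y),\qquad r_l=\ell^{-m}\la^{k-lq}.
$$
Thus $w_{k,m}(\theta_k)$ is the probability that independent letters $e_l$, with means $\chi_{r_l}(\theta_{lq})$, form an admissible word. The following properties result.

\smallskip
(a) $w_{k,m}(\theta_k)\in[0,1]$ is a non-increasing function of the two quantities $k$ and $m+\alpha k$.

(b) $w_{k,m}$ is Lipschitz with constant $C\ell^m\gamma^{-k}$.

(c) Let $G_k$ be the set of $y$ for which the word $(\one_\Gamma(\ell^{k-lq}y))_{l\le N}$ is admissible. Then $w_{k,m}=1$ within distance $\ell^{-m}\gamma^k$ of $G_k$. By the maximal ergodic theorem, $|G_k|\ge1-\eta$.

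\smallskip
Fix an integer $m_0\ge0$ with $\ell^{-m_0}\le r_0$, and put $c=c_2/20$. Note that $c$ does not depend on $\eta$.

\begin{proposition}\label{l2-p}
If $m\ge m_0$, $q$ divides $k$, and $g$ has frequency $\ell^m$, then
$$
\|P^k(w_{k,m}g)\|\le C_\eta\,\ell^{-ck}\big(\|g\|+\ell^{-m-(\alpha+1/2)k}\|\partial_\theta g\|\big).
$$
\end{proposition}

\begin{proof}
Each admissible word contributes a composition of $N$ of the operators of Lemma~\ref{block-l}. After $l$ of them have been applied, we use the norm $\|\cdot\|+\kappa_l|\cdot|_r$, where $1/r$ is the current frequency and
$$
\kappa_l=\kappa_*\min\{1,\ \ell^{-(\alpha+1/2)k}\gamma^{-lq}\},\qquad\kappa_*=\ell^{-c_2q/2}.
$$
Since $\kappa_{l+1}\gamma^q\le\kappa_l\le1$, a letter $1$ multiplies the norm by at most $C\ell^{\eps q}$, and a letter $0$ by at most $C\ell^{q/2}$. For $l\ge3N/4$ we have $\kappa_l=\kappa_*$, because $\alpha<1$. From then on, by \eqref{neutral-e} and \eqref{gain-e}, a letter $1$ multiplies the norm by at most $C\ell^{(\eps-c_2/2)q}$.

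There are at most $\eps N$ letters $0$ and at most $2^N$ words. So the total factor is at most
$$
(2C)^N\,\ell^{3\eps k/2}\,\ell^{-(c_2/2)(k/4-q-\eps k)}\le C_\eta(2C)^N\ell^{-c_2k/10}.
$$
As $q$ is large, $(2C)^N\le\ell^{c_2k/20}$.
\end{proof}

The weights depend on the frequency, so we combine them by summation by parts. Fix a real Schwartz function $K$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $K_m(t)=\ell^mK(\ell^mt)$, and let $f_m=K_m*f$ denote convolution in $t$. Then $f_{m+1}-f_m$ has frequency $\ell^m$. Writing $w_m=w_{k,m}$, we have for integers $m_1<M$
\begin{equation}\label{abel-e}
f_M=w_{m_1}f_{m_1}+\sum_{m=m_1}^{M-1}w_m(f_{m+1}-f_m)+f^\flat,
\end{equation}
where
$$
f^\flat=(1-w_M)f_M-\sum_{m=m_1}^{M-1}(w_m-w_{m+1})f_{m+1}.
$$
By (a) and (c),
\begin{equation}\label{flat-e}
|f^\flat|\le2(1-w_M)\max_{m_1\le m\le M}|f_m|,\qquad \|f^\flat\|_1\le C\eta\,\sup_\theta\|f(\theta,\cdot)\|_1 .
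\end{equation}

\subsection{Absolute continuity.}

\begin{proposition}\label{ac-p}
The measure $\mu$ has a density $\rho$.
\end{proposition}

\begin{proof}
For an integer $m\ge m_0$, let $k=k(m)$ be the largest multiple of $q$ such that $m'=m-\alpha k\ge m_0$. Put $\psi_m=w_{k,m'}(\theta_k)$. These functions on $\cS$ decrease with $m$, and satisfy $\psi_{m_0}=1$ and $\EE\psi_m\ge1-\eta$. Let $\mu[\psi]$ be the image of $\psi\PP$ under $p_0$. Then
$$
(K_{m+1}-K_m)*\mu[\psi_m]=P^k(w_{k,m'}g),\qquad g=(K_{m'+1}-K_{m'})*\mu .
$$
Since $m'\le m_0+q$ and the curves $S(\cdot,a)$ are uniformly Lipschitz, $\|g\|+\|\partial_\theta g\|\le C_\eta$. By Proposition~\ref{l2-p}, the displayed functions are summable in $L^2$. As in \eqref{abel-e},
\begin{align*}
K_M*\mu=K_{m_0}*\mu&+\sum_{m=m_0}^{M-1}(K_{m+1}-K_m)*\mu[\psi_m]\\
&+K_M*\mu[1-\psi_M]-\sum_{m=m_0}^{M-1}K_{m+1}*\mu[\psi_m-\psi_{m+1}].
\end{align*}
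The terms on the second line have total $L^1$ norm at most $C\eta$. Letting $M\to\infty$, we see that the singular part of $\mu$ has mass at most $C\eta$. But $\eta$ is arbitrary.
\end{proof}

Since $p_{i+k}$ has density $\rho$ and $A^k(p_{i+k})=p_i$, we obtain
\begin{equation}\label{markov-e}
\PP(p_{i+k}=z\mid p_i)=(\la\ell)^{-k}\rho(z)/\rho(p_i),\qquad z\in A^{-k}(p_i).
\end{equation}

\begin{corollary}\label{transversal-c}
If $a'$ is a copy of $a$ that is conditionally independent of it given $p_0$, then $Y(\theta,a')\ne Y(\theta,a)$ almost surely.
\end{corollary}

\begin{proof}
If the slopes agree, then $(S_q,Y_q)(\theta_q')$ lies in a rectangle with sides $2R\la^q$ and $2R\gamma^q$ determined by $(\theta,a)$. By \eqref{markov-e} and Proposition~\ref{count-p}(2), for any $L>1$ this has probability at most
$$
\eta+2\mu(\rho\notin[1/L,L])+CL^2\ell^{-c_1q}.
$$
Choose $L$ large, $\eta$ small, and then $q$ large.
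\end{proof}

\subsection{Uniform mixing.}
Let $\cQ_v$ be the partition of the cylinder into half-open grid squares of side $\ell^{-\lfloor v\rfloor}$. Let $\cW_v$ be the finite collection of all unions of squares of $\cQ_v$ that meet $\Omega$.

In what follows $n$ tends to infinity along an arbitrary sequence of integers. We call a sequence $k_n$ \emph{divisible} if each fixed integer divides $k_n$ for all large $n$. Divisible sequences exist with any prescribed positive limit of $k_n/n$. They let us use Proposition~\ref{l2-p} for every $\eta$.

\begin{proposition}\label{mixing-p}
There is an integer $C_0$ with the following property. If $W_n\in\cW_n$ and $\mu(W_n)\ge1/2$, then there are $k_n'\ge1$ and $W_n'\in\cW_{C_0n}$ such that
$$
\overline{W_n'}\subset A^{k_n'}(\interior W_n)\quad\text{and}\quad\mu(W_n')\to1.
$$
\end{proposition}

\begin{proof}
By Proposition~\ref{ac-p}, $|W_n|$ is bounded away from zero. Fix a smooth non-negative bump function of integral $1$ supported in $[1/3,2/3]^2$. Let $f$ be the sum of its rescaled copies in the squares of $W_n$, so that $\int f=|W_n|$. Let $\rho_n$ be the convolution of $\rho$, in $t$, with a smooth probability density of width $\ell^{-n}$. Put
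$$
g=P^{3n}f-|W_n|\rho_n .
$$
This function is supported in a fixed annulus and has bounded $L^1$ norm on each fiber. By \eqref{deriv-e}, $|g|+|\nabla g|\le C\ell^{7n}$.

On integrals along fibers, $P$ acts as $\cR$. So $P^{2n}f$ has integral $|W_n|+O(\ell^{-n})$ on each fiber. Hence, over any $\theta$, each of the two terms of $g$ is an average over $y\in\ml^{-n}(\theta)$ of positive measures that have mass $|W_n|+O(\ell^{-n})$ and are supported within $C\la^n$ of $S_n(y)$. It follows that $\|K_m*g\|_1\to0$ for each fixed $m$.

Take a divisible sequence $k\sim9n/c$, and apply \eqref{abel-e} to $g$ with $m_1=m_0$ and $M=8n$. We have $\|g-g_M\|_1\le C\ell^{-n}$. By Proposition~\ref{l2-p} and \eqref{flat-e},
$$
\|P^kg\|_1\le C\ell^{-n}+\|g_{m_0}\|_1+C_\eta\,n\,\ell^{7n-ck}+C\eta .
$$
Thus $\|P^kg\|_1\to0$. Since $P\rho=\rho$ and $\rho_n\to\rho$ in $L^1$, we get $\|P^{k'}f-|W_n|\rho\|_1\to0$, where $k'=k+3n$. In particular $\mu(A^{k'}(\supp f))\to1$.

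Choose $C_0$ with $C_0n\ge k'+2n$. Let $W_n'$ be the union of the squares of $\cQ_{C_0n}$ that meet both $\Omega$ and $A^{k'}(\supp f)$. Local inverses of $A^{k'}$ expand by at most $C\la^{-k'}$. So every point of $\overline{W_n'}$ has a preimage within $C\ell^{-2n}$ of $\supp f$, and hence in $\interior W_n$.
\end{proof}

\section{Backward orbits}\label{backward-s}

For each $n$ choose an arbitrary point in every square of $\cQ_n$. Let $z_0$ be the point chosen in the square containing $p_0$. Let $z_i$ be the image of $z_0$ under the inverse branch of $A^i$ that sends $p_0$ to $p_i$. Then $z_i$ is a function of $p_i$, and
\begin{equation}\label{shadow-e}
\text{$z_i$ and $p_i$ differ by at most $\ell^{-n-i}$ in $\theta$, and by at most $C\ell^{-n+\alpha i}$ in $t$.}
\end{equation}
We only consider times $i\le n/2$, so all the points $z_i$ lie in a fixed annulus.

\subsection{Growth of dimension.}
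Put $c_3=(1-\alpha)/4$, and define the entropy deficiency
$$
\delta(i,v)=2v-H(\cQ_v(z_i)).
$$

\begin{lemma}\label{dimension-l}
We have $\delta(i,v)\le o(n)$, uniformly for $i\le n/2$ and $0\le v\le n+c_3i$.
\end{lemma}

\begin{proof}
As $\mu$ is absolutely continuous, $H(\cQ_v(p_i))\ge2v-o(n)$ for $v\le n$. By \eqref{shadow-e}, for all $v\ge0$,
\begin{equation}\label{trivial-e}
\delta(i,v)\le2(v-n+\alpha i)_++o(n).
\end{equation}
Fix $\eps'\in(0,1/4)$ and let $j=\lfloor\eps'n\rfloor$. We claim that if $i+j\le n/2$, $v\ge n/2$ and $v+\alpha j\le n+i$, then
\begin{equation}\label{recursion-e}
2\delta(i+j,v)\le\delta(i,v+\alpha j)+\delta(i,v-j)+o(n).
\end{equation}

We may take $v$ to be an integer. Let $a,a'\in\Sigma$ be two copies of the digits that follow time $i$, conditionally independent given $p_i$. Let $z,z'\in A^{-j}(z_i)$ be the corresponding copies of $z_{i+j}$. Put
$$
Z=\cQ_v(z),\quad Z'=\cQ_v(z'),\quad X=\cQ_{v-j}(z_i),\quad X'=\cQ_{v+\alpha j}(z_i).
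$$
Each of $Z,Z'$ determines $X$ up to a bounded number of choices. By submodularity,
$$
H(Z)+H(Z')\ge H(Z,Z')+H(X)-C .
$$
The pair $(Z,Z')$ determines the first $j$ digits of $a$ and of $a'$. By \eqref{markov-e}, given $p_i$ these $2j$ digits have entropy at least $2(1-\alpha)j-o(n)$. Since $X'$ is a function of $p_i$,
$$
H(Z,Z')\ge H(X')+2(1-\alpha)j-H(X'\mid Z,Z')-o(n).
$$
So \eqref{recursion-e} will follow once we show that $H(X'\mid Z,Z')=o(n)$.

Let $\phi$ be the difference of the $j$-th partial sums of $S(\cdot,a)$ and $S(\cdot,a')$. It differs from $S(\cdot,a)-S(\cdot,a')$ by a $C\gamma^j$-Lipschitz function. The law of $(\theta_i,a,a')$ does not depend on $i$ or $n$. So, by Corollary~\ref{transversal-c}, for each $\eta>0$ there is $\beta>0$ such that, for large $n$, with probability at least $1-\eta$,
\begin{equation}\label{cross-e}
|\phi(y)-\phi(\theta_i)|\ge\beta|y-\theta_i|\quad\text{whenever }|y-\theta_i|\le\beta .
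\end{equation}

Write $z_i=(x,t)$ and $r=\ell^{-v-\alpha j}$. By \eqref{shadow-e}, $|x-\theta_i|\le r$. The square $Z$ determines an interval of length $\ell^{j-v}\to0$ containing $x$. It also determines, up to $r$, the difference between $t$ and the $j$-th partial sum of $S(x,a)$. The same holds for $Z'$ and $a'$. So $(Z,Z')$ determines $\phi$, and determines $\phi(x)$ up to $2r$.

When \eqref{cross-e} holds, all the values of $x$ compatible with these data lie within $Cr/\beta$ of $\theta_i$. This leaves at most $C/\beta$ possibilities for $X'$. In any case there are at most $C\ell^{4j}$. Hence $H(X'\mid Z,Z')\le C_\eta+4\eta j$, which proves \eqref{recursion-e}.

Since $c_3<(1-\alpha)/2$, there is $s>0$ such that $e^{sc_3}(e^{s\alpha}+e^{-s})\le2$. We show, by induction on $\lfloor i/j\rfloor$, that for $i\le n/2$ and all $v\ge0$
\begin{equation}\label{profile-e}
\delta(i,v)\le C_1\,j\,e^{s\omega}+o(n),\qquad\omega=(v-n-c_3i)/j,
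\end{equation}
with $C_1$ independent of $\eps'$.

If $v<n/2$, this follows from \eqref{trivial-e}. If $i<j$, or if $v+\alpha j>n+i-j$, then $v-n+\alpha i\le3(\omega+2)_+\,j$, and \eqref{trivial-e} applies again. In the remaining case we use \eqref{recursion-e} at time $i-j$, the inductive hypothesis, and the choice of $s$. The induction has a bounded number of steps, so the errors remain $o(n)$.

For $v\le n+c_3i$, inequality \eqref{profile-e} gives $\delta(i,v)\le C_1\eps'n+o(n)$. As $\eps'$ is arbitrary, the lemma follows.
\end{proof}

\subsection{From full dimension to spreading.}

\begin{definition}
Let $i$ and $v$ depend on $n$. We say that $z_i$ is {\bf spread at scale} $v$ if $\PP(z_i\in E_n)\to0$ for every sequence $E_n$ of unions of squares of $\cQ_v$ with $|E_n|\to0$.
\end{definition}

By \eqref{shadow-e} and Proposition~\ref{ac-p}, $z_i$ is spread at scale $n-\alpha i$.

\begin{lemma}\label{step-l}
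Let $k$ be a divisible sequence such that $k/n$ has a positive limit. Suppose that $i+k\le n/2$, $b\ge n/2$ and $b+3k\le n+c_3i$. If $z_i$ is spread at scale $b$, then $z_{i+k}$ is spread at scale $b+k/2$.
\end{lemma}

\begin{proof}
Put $v=\lfloor b+k/2\rfloor$ and $m_1=\lfloor b-\alpha k\rfloor$; note that $m_1\to\infty$. Let $E=E_n$ be a union of squares of $\cQ_v$, contained in a fixed annulus, with $|E|\to0$. Choose a Schwartz function $\psi\ge0$, with $\psi\ge1$ on $[-1,1]$, whose Fourier transform is supported in $[-1,1]$. Put $\Theta(t)=\langle t\rangle^{-10}$. Using convolution in both variables, define
$$
f=\one_E*\big(\ell^{2v}\psi(\ell^v\theta)\psi(\ell^vt)\big),\qquad
u=\one_E*\big(\ell^{v+m_1}\Theta(\ell^v\theta)\Theta(\ell^{m_1}t)\big).
$$
Then $f\ge\one_E$, $f=f_v$ and $|f_{m_1}|\le Cu$. For $m_1\le m\le v$ we have $|f_m|+\ell^{-v}|\nabla f_m|\le C\Theta(t)$.

Fix $\eta>0$. By \eqref{abel-e} and \eqref{flat-e},
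\begin{equation}\label{three-e}
P^k\one_E\le CP^ku+|g|+CP^k\big((1-w_v)\Theta\big),
\end{equation}
where $g=\sum_{m=m_1}^{v-1}P^k(w_m(f_{m+1}-f_m))$. We evaluate each of the three terms at $z_i$.

\emph{First term.} For two points in one square of $\cQ_b$, corresponding preimages under $A^k$ differ by at most $C\ell^{-v}$ in $\theta$ and $C\ell^{-m_1}$ in $t$. So the values of $P^ku$ on each such square agree up to a factor $C$. Also $\int P^ku\le C|E|\to0$. Since $z_i$ is spread at scale $b$, we conclude that $P^ku(z_i)\to0$ in probability.

\emph{Second term.} We have $v-m_1\le(\alpha+1/2)k+1$, so Proposition~\ref{l2-p} gives $\|g\|_2\le C_\eta n\ell^{-ck}$. By \eqref{deriv-e} and (b), $g$ is Lipschitz with constant $Cn\la^{-2k}\ell^v$. Its oscillation on squares of $\cQ_{b+3k}$ is therefore at most $Cn\ell^{-k/2}$.

Fix $\eps'>0$, and let $X$ be the union of the squares of $\cQ_{b+3k}$ on which $|g|$ somewhere exceeds $\eps'$. For large $n$ we have $|X|\le\ell^{-ck}$. Splitting the entropy according to whether $z_i\in X$ gives
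$$
\delta(i,b+3k)\ge ck\,\PP(z_i\in X)-C .
$$
By Lemma~\ref{dimension-l}, $\PP(z_i\in X)\to0$. So $g(z_i)\to0$ in probability.

\emph{Third term.} By \eqref{shadow-e}, corresponding preimages of $z_i$ and $p_i$ under $A^k$ differ by a bounded amount in $t$, and by at most $\ell^{-n-i-k}\le\ell^{-v}\gamma^k$ in $\theta$. So, by (c), the third term at $z_i$ is at most $CP^k(\one_{G_k^c}\Theta)(p_i)$. For $L>1$, the integral of this quantity over the event $\rho(p_i)\le L$ is at most
$$
CL\int P^k(\one_{G_k^c}\Theta)\le CL\eta .
$$

Finally, by \eqref{markov-e}, on the event $\rho(p_i)\ge1/L$ we have
$$
\PP\big(z_{i+k}\in E,\ \rho(p_{i+k})\le L\ \big|\ p_i\big)\le\min\{1,L^2P^k\one_E(z_i)\}.
$$
Combining this with \eqref{three-e} and the three estimates,
$$
\limsup_n\PP(z_{i+k}\in E)\le2\mu(\rho\notin[1/L,L])+CL^3\eta .
$$
Let $\eta\to0$, and then $L\to\infty$.
\end{proof}

\begin{proposition}[Main]\label{coarse-p}
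Let $\kappa=c_3/50$. Suppose that $W_n$ is a union of squares of $\cQ_{(1+\kappa)n}$ and that $\mu(W_n)\to1$. Then there are times $i_n$ and sets $W_n'\in\cW_n$ such that $W_n'\subset A^{i_n}(W_n)$ and $\mu(W_n')\to1$.
\end{proposition}

\begin{proof}
Start at time $i_0=\lfloor n/10\rfloor$ and scale $b=n-\alpha i_0$. Take a divisible sequence $k\sim c_3i_0/6$. As long as $b\le n+c_3i_0/4$, Lemma~\ref{step-l} applies; each application adds $k$ to the time and $k/2$ to the scale. After a bounded number of applications the scale exceeds $n+c_3i_0/4$, and the time is at most $i_0+2(\alpha+c_3/4)i_0+k\le4i_0$. This gives times $i=i_n\le n/2$, independent of the chosen points, such that $z_i$ is spread at scale $(1+\kappa)n$.

We claim that $\PP(z_i\in W_n)\to1$. Given $\eta>0$, take $L$ and a compact set $X\subset\{\rho\ge1/L\}$ with $\mu(X)>1-\eta$. By \eqref{shadow-e}, the distance from $z_i$ to $p_i$ is at most $r_n=C\ell^{-n/2}$. Let $E_n$ be the union of the squares of $\cQ_{(1+\kappa)n}$ that lie outside $W_n$ and come within $r_n$ of $X$. Then
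$$
|E_n|\le L(1-\mu(W_n))+\big|\{z:0<\dist(z,X)\le2r_n\}\big|\to0 .
$$
So $\PP(z_i\notin W_n)\le\eta+\PP(z_i\in E_n)\le\eta+o(1)$, which proves the claim.

The chosen points were arbitrary. In each square of $\cQ_n$ that is not contained in $A^i(W_n)$, choose the point outside $A^i(W_n)$. Since $z_0=A^i(z_i)$, the event $z_i\in W_n$ then forces the whole square containing $p_0$ to lie in $A^i(W_n)$. Let $W_n'$ be the union of the squares of $\cQ_n$ that meet $\Omega$ and lie in $A^i(W_n)$. Then $\mu(W_n')\ge\PP(z_i\in W_n)\to1$.
\end{proof}

\subsection{Proof of Theorem~\ref{cover-th}.}
We may assume $\eps<1/2$. Let $\cW_n^*$ be the collection of those $W\in\cW_n$ with $\mu(W)>1-\eps$. It is finite and non-empty. We claim that, for large $n$, every $W\in\cW_n^*$ admits $W'\in\cW_n^*$ and $k\ge1$ such that
\begin{equation}\label{arrow-e}
\overline{W'}\subset A^k(\interior W).
\end{equation}

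Otherwise there are counterexamples $W_n$ along a sequence $n\to\infty$. Put $n_l=\lceil(1+\kappa/2)^ln\rceil$, and fix $l_0$ with $(1+\kappa/2)^{l_0}\ge C_0$. Proposition~\ref{mixing-p} gives a union of squares of $\cQ_{n_{l_0}}$, of measure tending to $1$, whose closure $X_n$ lies in an iterate of $\interior W_n$. Apply Proposition~\ref{coarse-p} with $n_{l_0-1},\dots,n_0=n$ in turn. We obtain $W_n'\in\cW_n$, with $\mu(W_n')\to1$, contained in an iterate of the compact set $X_n$. So \eqref{arrow-e} holds, a contradiction.

Fix a large $n$. The map $W\mapsto W'$ of the finite set $\cW_n^*$ has a periodic point. Composing \eqref{arrow-e} around the cycle, we see that the closure of this periodic point satisfies (1). Call this closure $W$. Its points have bounded backward orbits, so $W\subset\Omega\subset U_0$.

Since $A^N$ is a local homeomorphism and $W$ is compact, there are finitely many closed discs $B_j\subset\interior W$, on each of which $A^N$ is injective, and compact sets $X_j\subset\interior A^N(B_j)$ that cover $W$. If $F$ is uniformly close to $A$, then $F^N|_{\partial B_j}$ still has winding number $\pm1$ around each point of $X_j$. So $X_j\subset F^N(B_j)$. Thus $W\subset F^N(W)$, and therefore $W\subset\Omega_F$. \qed

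\subsection{Proof of Theorem~\ref{main-th}.}
If $\Omega$ is a Jordan curve or $\la\ell\le1$, the interior is empty, by Proposition~\ref{thin-p} in the second case. Otherwise Theorem~\ref{cover-th} gives $\mu(\interior\Omega)=1$. As $\Omega$ is the support of $\mu$, the interior is dense in $\Omega$. \qed

\section{Examples.}\label{example-s}

\subsection{Maps of the punctured plane.}
Suppose that $\tau=g\circ\ml-\la g$ with $g$ continuous. Comparing Fourier coefficients gives
$$
\sum_{n\ge0}\la^n\widehat\tau(\ell^n)=0,
$$
as in \cite[Lemma 3.2]{BKRU}. This fails for $\cos2\pi\theta$. For $\ell=2$ it also fails for each of the functions $\tau_\beta(\theta)=(2\pi)^{-1}\cos2\pi(\beta-2\theta)$. All of these therefore have attractors with interior whenever $\la\ell>1$.

The functions $\tau_\beta$ arise from the family
$$
f_{\la,c}(z)=(\la|z|+1-\la)\frac{z^2}{|z|^2}+c,\qquad z\in\mathbb C\setminus\{0\}.
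$$
For small $c$ this map has an attractor near the unit circle. By \cite[Proposition 7.2]{BKRU}, it is an annulus if $\la$ is close to $1$ and $c\ne0$ is small.

\begin{proposition}
For every $\la\in(1/2,1)$ and all sufficiently small $c\ne0$, the attractor of $f_{\la,c}$ has non-empty interior.
\end{proposition}

\begin{proof}
Write $c=|c|e^{2\pi i\beta}$ and $z=\exp2\pi(|c|t+i\theta)$, as in \cite[Lemma 7.3]{BKRU}. For bounded $t$,
$$
f_{\la,c}(z)=e^{4\pi i\theta}\big(1+|c|(2\pi\la t+e^{2\pi i(\beta-2\theta)})+O(|c|^2)\big).
$$
So in the coordinates $(\theta,t)$ the map is within $O(|c|)$ of $A_{\la,\tau_\beta}$, uniformly in $\beta$. Apply Theorem~\ref{cover-th}(2) and the compactness of the circle of parameters $\beta$.
\end{proof}

\subsection{With interior and no square integrable density.}\label{bad-ss}

\begin{proposition}
Let $\ell\ge3$ and $1/\ell<\la<(1-1/\ell)^2$. Let $\tau\not\equiv0$ be a smooth function that vanishes on $[0,1-1/\ell]$. Then $\Omega$ is the closure of its interior, but the density of $\mu$ is not in $L^2$.
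\end{proposition}

\begin{proof}
The function $S(\cdot,0)$ vanishes on $[0,1)$. If $\Omega$ were a Jordan curve, it would be the graph of the zero function, forcing $\tau\equiv0$. So Theorem~\ref{main-th} applies.

With probability $(1-1/\ell)^n$, none of $a_1,\dots,a_n$ equals $\ell-1$, and then $|S|\le R\la^n$. Hence $\mu(\{|t|\le R\la^n\})\ge(1-1/\ell)^n$. A density in $L^2$ would bound this measure by a constant times $\la^{n/2}$, which is impossible for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGT} A.~Avila, S.~Gou\"ezel and M.~Tsujii. Smoothness of solenoidal attractors. \emph{Discrete Contin. Dyn. Syst.} 15 (2006), 21--35.

\bibitem{BKRU} R.~Bam\'on, J.~Kiwi, J.~Rivera-Letelier and R.~Urz\'ua. On the topology of solenoidal attractors of the cylinder. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006), 209--236. Statement numbers refer to arXiv:math/0403523.

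\bibitem{BHR} B.~B\'ar\'any, M.~Hochman and A.~Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.} 216 (2019), 601--659.

\bibitem{BH} T.~B\'enard and W.~He. Multislicing and effective equidistribution for random walks on some homogeneous spaces. Preprint, 2024.

\bibitem{BD} C.~Bonatti and L.~J. D\'iaz. Persistent nonhyperbolic transitive diffeomorphisms. \emph{Ann. of Math.} 143 (1996), 357--396.

\bibitem{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes. Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus. \emph{J. Amer. Math. Soc.} 24 (2011), 231--280.

\bibitem{CT} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Second edition, Wiley, 2006.

\bibitem{CJPPS} M.~Cs\"ornyei, T.~Jordan, M.~Pollicott, D.~Preiss and B.~Solomyak. Positive-measure self-similar sets without interior. \emph{Ergodic Theory Dynam. Systems} 26 (2006), 755--758.

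\bibitem{Do} D.~Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} 147 (1998), 357--390.

\bibitem{GPU} D.~Galli, E.~Passaglia and A.~Ulliana. Geometric properties of higher dimensional solenoidal attractors. arXiv:2607.27089.

\bibitem{Ho} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{LR} G.~Leclerc and H.~Ren. Fourier decay of SRB measures for skew products. arXiv:2609.17743.

\bibitem{LPTX} J.~Li, W.~Pan, Y.~Tong and D.~Xu. Dimensions of surface repellers and attractors of non-linear planar IFSs. arXiv:2608.30744.

\bibitem{MY} C.~G. Moreira and J.-C. Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.} 154 (2001), 45--96.

\bibitem{Re} H.~Ren. A dichotomy for the dimension of SRB measure. \emph{Adv. Math.} (2024); arXiv:2208.04576.

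\bibitem{RS} H.~Ren and W.~Shen. A dichotomy for the Weierstrass-type functions. \emph{Invent. Math.} 226 (2021), 1057--1100.

\bibitem{Ts} M.~Tsujii. Fat solenoidal attractors. \emph{Nonlinearity} 14 (2001), 1011--1027.

\bibitem{Va} P.~P. Varj\'u. Absolute continuity of Bernoulli convolutions for algebraic parameters. \emph{J. Amer. Math. Soc.} 32 (2019), 351--397.

\end{thebibliography}

\end{document}
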